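# Toral groups, circular groups, and the Euler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study groups of homeomorphisms of the plane that commute with $\mathbb Z^2$, that is, groups acting on the torus. We assume no smoothness, amenability or invariant measure. We show that a minimal action with bounded deviation in a rational direction has a one-dimensional factor. We also show that if no element has a rotation set with interior, then some component of the Euler class satisfies a Milnor–Wood inequality with an absolute constant. As an application, every action on the torus by homeomorphisms of a lattice in $\mathrm{SL}(n,\mathbb R)$, $n\ge3$, uniform or not, has a finite orbit.

## 1 Introduction

When does an action of a group on the plane force an action on a line or a circle? Calegari [6] proved that a group of orientation-preserving $C^1$ diffeomorphisms of $\mathbb R^2$ with a bounded orbit is circularly orderable. He also showed that the Milnor–Wood inequality fails for planar actions. The first result rests on Thurston's stability theorem, which has no topological counterpart: Hyde [14] showed that the group of homeomorphisms of the disc fixing the boundary is not left-orderable. Actions by homeomorphisms therefore need other mechanisms.

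We give two such mechanisms for planar groups commuting with $\mathbb Z^2$. If $G$ acts on $T^2=\mathbb R^2/\mathbb Z^2$ by homeomorphisms isotopic to the identity, its lifts form a central extension
$$0\to\mathbb Z^2\to\widetilde G\to G\to1,$$
whose class $e\in H^2(G;\mathbb Z^2)$ is the *Euler class*. A linear form $\lambda$ on $\mathbb R^2$ gives a component $\lambda(e)\in H^2(G;\mathbb R)$. The action has *bounded deviation in the direction* $\lambda$ if the oscillation of $\lambda\circ g-\lambda$ is bounded independently of $g\in\widetilde G$.

For a single minimal homeomorphism, bounded deviation in a rational direction gives a circle factor, by the Gottschalk–Hedlund theorem. Jäger [15] and Jäger–Tal [16] obtained such factors for conservative homeomorphisms. These arguments use the additivity of the rotation number, which fails for non-amenable groups. In fact the factor need not exist in the given direction (Example 2.1.1). We show that it always exists in some direction.

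A second motivation is the Zimmer program. Higher rank lattices have finite orbits on the circle (Ghys [10], Burger–Monod [5]), and in fact act there through finite groups (Deroin–Hurtado [8]). For diffeomorphisms in higher dimensions there is the work of Brown, Fisher and Hurtado [4]. We know of no published analogue of the finite orbit theorem for general lattices acting by homeomorphisms on the torus.

### 1.1 Statement of results

Section 2 recalls the background and the results we quote. Except in Theorem D, actions on $T^2$ are by homeomorphisms isotopic to the identity, and they need not be faithful.

Section 3 concerns minimal actions.

**Theorem A.** *Let a countable group $G$ act minimally on $T^2$, with bounded deviation in a non-zero rational direction. Then there are a non-zero linear form $\kappa$, an orientation-preserving action of $\widetilde G$ on $\mathbb R$ in which each $m\in\mathbb Z^2$ translates by $\kappa(m)$, and a continuous equivariant surjection $\mathbb R^2\to\mathbb R$.*

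If $\kappa(\mathbb Z^2)$ is discrete, the action on $T^2$ is an extension of an action of $G$ on a circle, whose Euler class is a multiple of $\kappa(e)$. Otherwise $\widetilde G$ acts on $\mathbb R$ by translations and $\kappa(e)=0$. Conversely, such a factor forces bounded deviation in the direction $\kappa$.

Section 4 drops both hypotheses. Call an element *fat* if its rotation set $\rho(g)$ has non-empty interior. A *height function* is the second coordinate of a lift of a homeomorphism of $T^2$.

**Theorem B.** *There is an absolute constant $C$ with the following property. Let a countable group $G$ act on $T^2$ with no fat element. Then:*

1. *For every finite $S\subset\widetilde G$ there is a height function $h$ such that $h\circ g-h$ has oscillation at most $C$ for all $g\in S$.*
2. *There is a non-zero linear form $\lambda$ that is constant on each rotation set. Either $\lambda\circ\rho$ is a homomorphism on $\widetilde G$, or $\lambda$ is primitive integral and $\lambda\circ\rho$ is a homogeneous quasimorphism of defect at most $2C$.*

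When bounded cohomology vanishes, we again obtain a circle.

**Theorem C.** *Let $G$ be a countable group whose finite index subgroups all have finite abelianization and satisfy $H^2_b(\,\cdot\,;\mathbb R)=0$. Suppose $G$ acts on $T^2$ with no fat element. Then either the action has a finite orbit, or a finite index subgroup of $G$ acts on the circle with infinite image.*

**Theorem D.** *Let $\Gamma$ be a lattice in a connected simple linear Lie group of real rank at least two whose symmetric space is not Hermitian. Then every action of $\Gamma$ by homeomorphisms on the torus or the Klein bottle has a finite orbit.*

These results fall short of the topological Zimmer conjecture in dimension two. Theorem D gives a finite orbit, not a finite image, and it omits the Hermitian groups. Our methods do not reach the sphere or the disc.

## 2 Background

### 2.1 Deviation and rotation sets

We write $y$ for the second coordinate on $\mathbb R^2$, $e_1,e_2$ for the standard basis, and $Q=[0,1]^2$. "Periodic" means $\mathbb Z^2$-periodic.

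Let $h$ be a continuous function such that $h-\lambda$ is periodic for a linear form $\lambda$, the *linear part* of $h$. For $g\in\widetilde G$ the function $h\circ g-h$ is periodic. Its range is a compact interval $I_h(g)$, whose length we denote by $\operatorname{dev}_h(g)$. The linear part of a height function is a primitive integral form.

The *rotation set* $\rho(g)$ consists of all limits of $(g^{n_i}x_i-x_i)/n_i$ with $n_i\to\infty$. It is non-empty, compact and convex, and $\rho(g^k)=k\rho(g)$; see [19]. Directly from the definitions,
$$\lambda(\rho(g))\subset I_h(g),\qquad I_h(gg')\subset I_h(g)+I_h(g').\tag{1}$$

**Example 2.1.1.** Let $\pi$ be a cocompact torsion-free Fuchsian group, and let $\pi\times\pi$ act on $S^1\times S^1$. This action is minimal and has bounded deviation in every direction. It has no factor with $\kappa(e_1)=\kappa(e_2)=1$. Indeed, the diagonal copy of $\pi$ would act on that factor with twice the Euler number allowed by the Milnor–Wood inequality.

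### 2.2 The fine curve graph

The vertices of the *fine curve graph* $\mathcal C^\dagger$ are the essential simple closed curves in $T^2$. Two are adjacent if they meet in at most one point. We use three facts.

- The graph $\mathcal C^\dagger$ is connected and Gromov hyperbolic (Bowden–Hensel–Webb [1]; see also [2]).
- A homeomorphism isotopic to the identity is loxodromic on $\mathcal C^\dagger$ if and only if it is fat [2].
- Let $S$ be a finite set of isometries of a geodesic $\delta$-hyperbolic space, with no loxodromic element in $S\cup S^2$. Then $\inf_x\max_{s\in S}d(x,sx)$ is at most an absolute constant times $\delta$ (Breuillard–Fujiwara [3, Theorem 1.4]).

Together they give the following.

**Lemma 2.2.1.** *There is an absolute constant $D$ such that, if $G$ acts with no fat element and $S\subset G$ is finite, some vertex of $\mathcal C^\dagger$ is moved at most $D$ by every element of $S$.*

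### 2.3 Prime ends and decompositions

Let $U$ be a complementary component of a continuum with more than one point in $S^2$. The homeomorphisms of $S^2$ preserving $U$ act on its circle of prime ends. One that acts trivially fixes $\partial U$ pointwise, because accessible points are dense. See [21] and [6, §3.1].

Moore's theorem [20] says that the quotient of $S^2$ by a non-trivial upper semicontinuous decomposition into non-separating continua is a sphere. The components of the fibres of a continuous map from $S^2$ to a Hausdorff space form an upper semicontinuous decomposition.

## 3 Minimal actions with bounded deviation

In this section $G$ satisfies the hypotheses of Theorem A. After a linear change of coordinates, the direction of bounded deviation is $y$. Fix a probability measure $\mu$ on $\widetilde G$ with full support. The group $\widetilde G$ acts minimally on $\mathbb R^2$ and on the annulus $\mathbb A=\mathbb R^2/\mathbb Ze_1$.

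We first replace $y$ by a harmonic function, as Deroin, Kleptsyn, Navas and Parwani [9] do in dimension one. This function defines an invariant preorder. The main point is that the preorder has connected "light cones". Their left edges then order the plane.

### 3.1 A harmonic height

**Lemma 3.1.1.** *Let $f$ be a bounded, periodic, upper semicontinuous function with $f(x)\le\sum_g\mu(g)f(gx)$ for all $x$. Then $f$ is constant.*

*Proof.* The set where $f$ attains its maximum is closed, non-empty and invariant. ∎

**Lemma 3.1.2.** *There is a continuous function $h$ with linear part $y$ such that*
$$\sum_g\mu(g)\big(h(gx)-h(gx')\big)=h(x)-h(x')\qquad\text{for all }x,x'.\tag{2}$$

*Proof.* Let $C_0=\sup_g\operatorname{dev}_y(g)$. For a function $f$ with $f-y$ bounded and periodic, put
$$Mf(x)=\sum_g\mu(g)\big(f(gx)-y(g0)\big).$$
The terms differ from $y(x)$ by a uniformly bounded amount. So $M$ preserves this class of functions, and it preserves semicontinuity. It is monotone and commutes with adding constants.

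The function $M^ny$ is an average of functions $y\circ g-\text{const}$, so $M^ny-y$ has oscillation at most $C_0$. Its supremum is subadditive in $n$ and its infimum is superadditive. Hence there is $d$ with $|M^ny-y-nd|\le C_0$ for all $n$. Replace $M$ by $M-d$.

Let $h^+$ be the upper semicontinuous envelope of $u=\limsup M^ny$. Fatou's lemma gives $Mu\ge u$. Thus $Mh^+$ is an upper semicontinuous majorant of $u$, and so $Mh^+\ge h^+$. Likewise the lower semicontinuous envelope $h^-$ of $\liminf M^ny$ satisfies $Mh^-\le h^-$.

By Lemma 3.1.1, $h^+-h^-$ is constant. Therefore $h=h^+$ is continuous and $Mh=h$, which gives (2). ∎

Note that $C_1=\sup_g\operatorname{dev}_h(g)$ is finite.

### 3.2 Connected futures

**Definition 3.2.1.** Write $x\preceq x'$ if $h(gx)\le h(gx')$ for every $g\in\widetilde G$. A *class* is an equivalence class of this preorder.

The preorder is closed and $\widetilde G$-invariant, and it descends to $\mathbb A$. If $h(x')\ge h(x)+C_1$ then $x\preceq x'$. By (2),
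$$x\preceq x'\ \text{ and }\ h(x)=h(x')\quad\Longrightarrow\quad x'\preceq x.\tag{3}$$

Compactify $\mathbb A$ to a sphere by adding its two ends $\pm\infty$. For $x\in\mathbb A$ let
$$J^+(x)=\{w:x\preceq w\}\cup\{+\infty\}.$$
This is a compact neighbourhood of $+\infty$. Let $F^+(x)$ be its component containing $+\infty$. Define $J^-(x)$ and $F^-(x)$ symmetrically.

**Lemma 3.2.2.** *Every $x\in\mathbb A$ belongs to $F^+(x)$ and to $F^-(x)$.*

*Proof.* Let $\mathcal F=\{(x,w)\in\mathbb A\times\mathbb A:w\in F^+(x)\}$. This set is non-empty and invariant. It is closed, since a Hausdorff limit of continua is a continuum.

On $\mathcal F$ the function $h(w)-h(x)$ is non-negative. Its sublevel sets are compact modulo the diagonal action of $e_2$. So it attains its minimum $\eta$, at a pair $(x,w)$ say.

Each pair $(gx,gw)$ lies in $\mathcal F$, and by (2) the average of $h(gw)-h(gx)$ is $\eta$. Hence $h(gw)-h(gx)=\eta$ for every $g$. For any $w'\in F^+(x)\cap\mathbb A$ and any $g$, we get
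$$h(gw')\ge h(gx)+\eta=h(gw).$$
So the continuum $F^+(x)$ lies in $J^+(w)$. It contains $w$ and $+\infty$, and therefore $w\in F^+(w)$.

The set of points $w$ with $w\in F^+(w)$ is thus non-empty. It is closed and invariant, so it is all of $\mathbb A$. The argument for $F^-$ is symmetric. ∎

### 3.3 Collapsing the classes

**Lemma 3.3.1.** *If some class separates the two ends of $\mathbb A$, then Theorem A holds with $h$ as the factor map.*

*Proof.* The set of points whose class separates the ends is invariant. It is also closed: if $x_n\to x$ and a path joining the ends meets the class of every $x_n$, then it meets the class of $x$. By minimality, every class separates the ends.

For any $x,x'$, the continuum $F^-(x)\cup F^+(x)$ contains both ends, so it meets the class of $x'$. Hence $x$ and $x'$ are comparable. By (3), $x\preceq x'$ if and only if $h(x)\le h(x')$. So each $g$ induces an increasing bijection of $h(\mathbb R^2)=\mathbb R$. ∎

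From now on suppose that no class separates the ends.

**Construction 3.3.2.** Let $Z\subset\mathbb A$ be a component of a class. We claim that $Z$ does not separate the sphere. Otherwise it has a complementary component $W$ containing neither end. For $w\in W$, both $F^+(w)$ and $F^-(w)$ meet $Z$. So $W$ lies in the class of $Z$, and since $W\cup Z$ is connected, $W\subset Z$. This is absurd.

The classes, together with the two ends, are the fibres of the continuous map $(h\circ g)_{g\in\widetilde G}$ from the sphere to $[-\infty,\infty]^{\widetilde G}$. By Moore's theorem, collapsing their components yields a sphere, and hence a new annulus. The collapsing map is cell-like, so it induces an isomorphism of the fundamental groups of the annuli. It therefore lifts to a $\widetilde G$-equivariant map of planes.

The function $h$ descends. So $\mathbb Z^2$ acts freely, properly and cocompactly on the new plane, and we may choose coordinates in which this action is standard. The new action is minimal, and $h$ still has linear part $y$, satisfies (2) and has bounded deviation. A factor of the new action is a factor of the old one.

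We may therefore assume that **every class is totally disconnected**. We now work in the plane.

### 3.4 Causal curves

A *causal curve* is a continuous map $\gamma:\mathbb R\to\mathbb R^2$ with $h(\gamma(t))=t$ and $\gamma(s)\preceq\gamma(t)$ for $s\le t$.

If two causal curves meet, they do so at the same parameter. Following one up to that point and the other afterwards gives a causal curve. By (3), $h\circ g\circ\gamma$ is strictly increasing, so $g\gamma$ is a causal curve after reparametrization.

The next two lemmas are a version of Koch's arc theorem [17].

**Lemma 3.4.1.** *For every $r>0$ there is $\eta>0$ with the following property. If $x_0\preceq\dots\preceq x_k$, all $|x_{i+1}-x_i|\le\eta$, and $h(x_k)-h(x_0)\le\eta$, then $|x_k-x_0|\le r$.*

*Proof.* Otherwise take counterexamples with $\eta\to0$. Stop each at its first exit from the $r$-ball about $x_0$, and translate it so that $x_0\in Q$. A Hausdorff limit is a continuum of diameter at least $r$. It contains a point $x$ such that all its points $w$ satisfy $x\preceq w$ and $h(w)=h(x)$. By (3) it lies in a class, a contradiction. ∎

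**Lemma 3.4.2.** *For each $x$, the set of causal curves through $x$ is non-empty, and is compact for locally uniform convergence.*

*Proof.* Causal curves are equicontinuous by Lemma 3.4.1, and $\preceq$ is closed. This gives compactness.

Fix a small $\varepsilon>0$. By Lemma 3.2.2 and the boundary bumping theorem, each point $w$ lies in a continuum of points $\succeq w$ that is contained in the closed $\varepsilon$-ball about $w$ and reaches its boundary. There is $\delta>0$, independent of $w$, such that $h\ge h(w)+\delta$ somewhere on this continuum. Otherwise a Hausdorff limit would again be a non-degenerate continuum in a class. The same holds downwards.

So there is a chain $\dots\preceq x_{-1}\preceq x_0=x\preceq x_1\preceq\cdots$ with steps of length at most $\varepsilon$, each raising $h$ by at least $\delta$. Let $\gamma_\varepsilon(t)$ be the first $x_i$ with $h(x_i)\ge t$. By Lemma 3.4.1 these maps are asymptotically equicontinuous as $\varepsilon\to0$. A subsequence converges locally uniformly to a causal curve through $x$. ∎

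### 3.5 Left and right

Since $h-y$ is bounded, a causal curve $\gamma$ is a properly embedded line that meets each horizontal strip in a compact set.

For $p\notin\gamma$, follow a continuous argument of $\gamma(s)-p$ that lies in $(-\pi,0)$ for $s\ll0$. For $s\gg0$ it lies in $(0,\pi)+2\pi k$, where the integer $k=k(\gamma,p)$ is locally constant in $p$. It equals $0$ at the far left of any horizontal strip and $-1$ at the far right. So these two values distinguish the two complementary components, which we call the *left* and *right* of $\gamma$. Each element of $\widetilde G$ moves points a bounded distance, so it respects left and right.

**Lemma 3.5.1.** *Let $\gamma,\gamma'$ be causal curves with $p=\gamma(t)\ne q=\gamma'(t)$. Then $q$ is on the right of $\gamma$ if and only if $p$ is on the left of $\gamma'$.*

*Proof.* The vector $\gamma'(s')-\gamma(s)$ is non-zero when $s\ne s'$, and also on a small square about $(t,t)$. The union of these regions is simply connected, so the vector has a continuous argument there. Normalize it to lie in $(-\pi,0)$ when $s'-s\ll0$. It then lies in $(0,\pi)+2\pi k$ when $s'-s\gg0$, for some integer $k$.

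Restricting to $s=t$ gives $k(\gamma',p)=k$. Restricting to $s'=t$ gives $k(\gamma,q)=-1-k$. ∎

For distinct $p,q$ with $h(p)=h(q)$, write $p<q$ if $q$ is on the right of a causal curve through $p$. By the lemma this does not depend on the curve, and exactly one of $p<q$ and $q<p$ holds.

The order of two causal curves is constant on any interval where they differ. Hence their pointwise minimum and maximum are causal curves.

The relation $<$ is transitive. Suppose $p<q<r$, and take curves $\gamma$ through $p$ and $\gamma'$ through $q$. Replacing $\gamma'$ by $\max(\gamma,\gamma')$, we may assume $\gamma\le\gamma'$ everywhere. The right of $\gamma'$ is then connected and misses $\gamma$, so it lies on the right of $\gamma$. It contains $r$, so $p<r$.

It follows that $p<p+e_1$ for all $p$, since the sequence $p+ne_1$ is monotone and is eventually on the right of any given causal curve.

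**Construction 3.5.2.** For each causal curve $\gamma$ through $x$, the causal curves through $x$ that are everywhere $\le\gamma$ form a closed set. By taking minima, these sets have the finite intersection property. By Lemma 3.4.2 there is a *leftmost* causal curve $\ell_x$ through $x$. Clearly $g\ell_x=\ell_{gx}$.

Suppose $\ell_x(t)=\ell_{x'}(t)$ for some $t\ge\max(h(x),h(x'))$. Switching from one curve to the other at $t$ shows that each is $\le$ the other after $t$, so they agree from then on. Hence the relation
$$x\trianglelefteq x'\quad\Longleftrightarrow\quad\ell_x(t)\le\ell_{x'}(t)\text{ for all large }t$$
is a total preorder on $\mathbb R^2$, and
$$\ell_x(t)\le\ell_{x'}(t)\text{ for one }t\ge\max(h(x),h(x'))\quad\Longrightarrow\quad x\trianglelefteq x'.\tag{4}$$
This preorder is $\widetilde G$-invariant, because $x\trianglelefteq x'$ says that a terminal ray of $\ell_{x'}$ misses the left of $\ell_x$.

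The point $x+e_1$ is strictly greater than $x$. Also, every compact set lies between $-ke_1$ and $ke_1$ for some $k$. To see this, enclose the set and the origin between two horizontal translates of $\ell_x$, with $h(x)$ very negative, and apply (4).

### 3.6 The factor

**Theorem A.** *Let a countable group $G$ act minimally on $T^2$, with bounded deviation in a non-zero rational direction. Then there are a non-zero linear form $\kappa$, an orientation-preserving action of $\widetilde G$ on $\mathbb R$ in which each $m\in\mathbb Z^2$ translates by $\kappa(m)$, and a continuous equivariant surjection $\mathbb R^2\to\mathbb R$.*

*Proof.* By Lemma 3.3.1 and Construction 3.3.2, we may assume that we have the preorder $\trianglelefteq$.

Let $\mathcal K$ be the set of $\trianglelefteq$-non-decreasing functions $\Phi:\mathbb R^2\to\mathbb R$ with $\Phi(0)=0$ and $\Phi(x+e_1)=\Phi(x)+1$. It contains $x\mapsto\max\{k\in\mathbb Z:ke_1\trianglelefteq x\}$. Its members are uniformly bounded on each compact set, so $\mathcal K$ is convex and compact for pointwise convergence.

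The maps $T_g\Phi(x)=\Phi(gx)-\Phi(g0)$ are continuous affine self-maps of $\mathcal K$. So is $\sum\mu(g)T_g$, and it commutes with $T_{e_2}$. By the Markov–Kakutani theorem these two maps have a common fixed point $\Phi$. Thus $\Phi(x+m)=\Phi(x)+\kappa(m)$ for a linear form with $\kappa(e_1)=1$, and
$$\Phi(x)=\sum_g\mu(g)\big(\Phi(gx)-\Phi(g0)\big).\tag{5}$$

We show that $\Phi$ is continuous. Let $\Phi^\pm$ be its upper and lower semicontinuous envelopes. The terms in (5) are uniformly bounded on compact sets, so $\Phi^+-\Phi^-$ satisfies the hypotheses of Lemma 3.1.1 and is constant. It therefore suffices to find, for each $\varepsilon>0$, an open set on which $\Phi$ varies by less than $\varepsilon$.

The level set $h^{-1}(0)$ separates the plane, so it is uncountable. Hence it has infinitely many points between some point and its translate by $e_1$. By (4), $\Phi$ is non-decreasing along the level set. So we can find $p<q$ in it with $\Phi(q)-\Phi(p)<\varepsilon$.

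Consider the set of points with $h>0$ that lie on the right of $\ell_p$ and on the left of $\ell_q$. It is open. It is non-empty, since it contains all points on the right of $\ell_p$ close to $\ell_p(t)$, for small $t>0$. By (4), $\Phi(p)\le\Phi\le\Phi(q)$ on it. So $\Phi$ is continuous, and it is therefore onto.

Finally, suppose $\Phi(x)=\Phi(x')$, with $x\trianglelefteq x'$ say. The numbers $\Phi(gx')-\Phi(gx)$ are non-negative, and they average to zero by (5). So they all vanish. Each $g$ thus induces a non-decreasing map of $\mathbb R$, with inverse induced by $g^{-1}$. ∎

## 4 Groups without fat elements

Guihéneuf and Militon [11] proved that a single torus homeomorphism has bounded orbits in $\mathcal C^\dagger$ exactly when it has bounded deviation in a rational direction. Hensel and Le Roux [13] give related criteria for loxodromic elements. A group without fat elements may have unbounded orbits, so we need a statement about finite sets with a uniform constant.

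We obtain it from an amalgamated product, modelled on the Jung–van der Kulk theorem for polynomial automorphisms of the plane. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. In this section, limits and boundedness of sequences are taken along $\omega$, and "for most $n$" refers to $\omega$.

### 4.1 An amalgam

For $f\in\operatorname{Homeo}(T^2)$ with lift $\tilde f$, let $\Delta(f)$ be the diameter of $\tilde f(Q)$. Let $V(f)\in[0,\infty]$ be the oscillation of $y\circ\tilde f$ on $\mathbb R\times[0,1]$. In the ultrapower of $\operatorname{Homeo}(T^2)$, put
$$K=\{(f_n):\Delta(f_n)\text{ is bounded}\},\qquad P=\{(f_n):V(f_n)\text{ is bounded}\},\qquad B=K\cap P.$$

A sequence is in $K$ exactly when suitable lifts stay a bounded distance from one matrix in $\mathrm{GL}(2,\mathbb Z)$. It is in $P$ exactly when $y\circ\tilde f_n\mp y$ is bounded, for suitable lifts and a suitable sign. So $K$ and $P$ are groups. The subgroup $B$ consists of the elements of $K$ whose matrix preserves the horizontal direction, and it has infinite index in $K$.

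**Lemma 4.1.1.** *The group $L=\langle K,P\rangle$ is the amalgamated product $K*_BP$.*

*Proof.* Say that a sequence $(\gamma_n)$ of essential simple closed curves *points in* a rational direction $v$ if the preimage of $\gamma_n$ in $\mathbb R^2$ contains an arc $a_n$ such that $\operatorname{diam}a_n\to\infty$ and the $a_n$ lie in strips of bounded width parallel to $v$.

A sequence points in at most one direction. Suppose $a_n$ and $a_n'$ witness two. Translate them by lattice vectors so that each passes near the origin and extends far on both sides. Then for most $n$, the arc $a_n$ meets each of $a_n'$, $a_n'+e_1$ and $a_n'+e_2$. So one component of the preimage of $\gamma_n$ is invariant under $\mathbb Z^2$, which is impossible.

Let $X$ be the set of sequences pointing horizontally, and $Y$ the set of those pointing in another rational direction. These sets are disjoint and non-empty. An element of $K$ transforms directions by its matrix. So $B$ preserves $X$ and $Y$, and $(K\setminus B)X\subset Y$.

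We show that $(P\setminus B)Y\subset X$. Let $(p_n)\in P\setminus B$, and choose lifts with $|y\circ\tilde p_n\mp y|\le R$. Then $\tilde p_n(Q)$ lies in the strip $|y|\le R+1$, and its horizontal extent tends to infinity.

If $(\gamma_n)\in Y$, the preimage of $\gamma_n$ contains an arc $b_n$ that lies in a fixed compact set and crosses the strip $|y|\le2R+2$. The arc $\tilde p_n(b_n)$ has bounded vertical extent and crosses the strip $|y|\le R+2$.

Suppose its diameter were bounded. Then the connected set $\tilde p_n(Q)$ would meet unboundedly many of its horizontal integer translates. Since $\tilde p_n$ commutes with $e_1$ up to sign, $Q$ would meet unboundedly many horizontal translates of $b_n$. This is false. So the diameter tends to infinity, and $(p_n\gamma_n)\in X$.

The ping-pong lemma for amalgams [18, §III.12] completes the proof. ∎

Let $\mathcal T$ be the Bass–Serre tree of $L$, and let $o$ be the vertex with stabilizer $P$. Let $\alpha_0\subset T^2$ be the circle $y=0$.

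**Lemma 4.1.2.** *If $f_n$ moves $\alpha_0$ at most $D$ in $\mathcal C^\dagger$ for most $n$, then $(f_n)$ lies in $L$ and moves $o$ at most $2D$.*

*Proof.* Let $j$ be the rotation through a right angle. Let $\beta$ be equal or adjacent to $\alpha_0$.

If $\beta$ is homotopic to $\alpha_0$, a lift of $\beta$ lies in a horizontal strip of height one. So $\beta=p\alpha_0$ for a homeomorphism with $V(p)\le2$. Otherwise $\beta$ crosses $\alpha_0$ once. By the Schoenflies theorem $\beta=pj\alpha_0$ for some $p$ preserving $\alpha_0$, and any such $p$ has $V(p)=1$.

Applying this along a path in $\mathcal C^\dagger$, we write $f_n=p_0j_1p_1\cdots j_Dp_D$ with $V(p_i)\le2$ and $j_i\in\{1,j\}$. The pattern of the $j_i$ is the same for most $n$. Elements of $P$ fix $o$, and $j\in K$ moves it a distance of two. ∎

### 4.2 The Milnor–Wood inequality

**Theorem B.** *There is an absolute constant $C$ such that, for every action of a countable group $G$ on $T^2$ with no fat element:*

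1. *For every finite $S\subset\widetilde G$ there is a height function $h$ with $\operatorname{dev}_h(g)\le C$ for all $g\in S$.*
2. *There is a non-zero linear form $\lambda$ that is constant on each rotation set. Either $\lambda\circ\rho$ is a homomorphism, or $\lambda$ is primitive integral and $\lambda\circ\rho$ is a homogeneous quasimorphism of defect at most $2C$.*

*Proof.* Suppose no constant works in (1). Then for each $n$ there is an action with no fat element, and a finite set $S_n$ of its homeomorphisms, such that every height function has deviation greater than $n$ for some element of $S_n$. We may take $S_n$ symmetric and containing the identity.

Apply Lemma 2.2.1 to the set $S_n^n$ of products of $n$ elements. After conjugating the action, each of these products moves $\alpha_0$ at most $D$.

Let $\widehat G$ be the subgroup of the ultrapower generated by all sequences $(s_n)$ with $s_n\in S_n$. Each of its elements is represented by a sequence lying in $S_n^n$ for most $n$. By Lemma 4.1.2, $\widehat G\subset L$ and $\widehat G$ has a bounded orbit in $\mathcal T$. It acts without inversions, so it fixes a vertex.

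Hence there is $\varphi=(\varphi_n)$ with $\varphi\widehat G\varphi^{-1}$ contained in $K$ or in $P$. In the first case all the matrices are the identity, so the group lies in $P$ anyway. The height functions $h_n=y\circ\tilde\varphi_n$ therefore have $\operatorname{dev}_{h_n}(s_n)$ bounded for every choice of $s_n\in S_n$. Choosing $s_n$ with deviation greater than $n$ gives a contradiction. This proves (1).

For (2), apply (1) to an exhaustion of $\widetilde G$ by finite sets. We get height functions $h_n$, with linear parts $\lambda_n$, such that each $g$ has $\operatorname{dev}_{h_n}(g)\le C$ for most $n$. By (1) of Section 2.1, for most $n$ the interval $\lambda_n(\rho(g))$ has length at most $C$, and
$$|\lambda_n(v''-v-v')|\le2C\qquad\text{for }v\in\rho(g),\ v'\in\rho(g'),\ v''\in\rho(gg').\tag{6}$$

Let $W\subset\mathbb R^2$ be the subspace of vectors $v$ for which $\lambda_n(v)$ is bounded, and let $\lambda_\infty=\lim\lambda_n$ on $W$. Then $\rho$ induces a homomorphism $\widetilde G\to\mathbb R^2/W$. Call its kernel $G_1$.

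For $g\in G_1$, the interval $\lambda_\infty(\rho(g^k))=k\lambda_\infty(\rho(g))$ has length at most $C$ for every $k$. So $\tau(g)=\lambda_\infty(\rho(g))$ is a single number. By (6), $\tau$ is a homogeneous quasimorphism on $G_1$ of defect at most $2C$.

If $W\ne\mathbb R^2$, take for $\lambda$ any non-zero form vanishing on $W$. If $W=\mathbb R^2$, the integral forms $\lambda_n$ are bounded, so most of them equal one primitive form $\lambda$. In that case $G_1=\widetilde G$ and $\tau=\lambda\circ\rho$. ∎

### 4.3 Invariant continua

The height functions $h_n$ need not converge. But we can take a limit of the regions above their level curves, seen from their lowest points. Such half-bounded invariant sets go back to Birkhoff. Once we have one, prime ends give a circle, as in [6, §3].

**Theorem C.** *Let $G$ be a countable group whose finite index subgroups all have finite abelianization and satisfy $H^2_b(\,\cdot\,;\mathbb R)=0$. Suppose $G$ acts on $T^2$ with no fat element. Then either the action has a finite orbit, or a finite index subgroup of $G$ acts on the circle with infinite image.*

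*Proof.* We keep the notation of the last proof. Since $\widetilde G/G_1$ is abelian, the image of $G_1$ in $G$ has finite index. The group $G_1$ is a central extension of this image. Bounded cohomology is unchanged by amenable kernels, so $H^2_b(G_1;\mathbb R)=0$ and $\tau$ is a homomorphism.

Let $N=\ker\tau$. Its image $G_2=N/(N\cap\mathbb Z^2)$ also has finite index in $G$. A lattice vector $m$ lies in $N$ exactly when $\lambda_n(m)=0$ for most $n$. So $N\cap\mathbb Z^2$ is infinite cyclic if most $\lambda_n$ coincide, and is trivial otherwise. In either case the end compactification $\Sigma$ of $\mathbb R^2/(N\cap\mathbb Z^2)$ is a sphere, and $G_2$ acts on it.

Fix an integer $k\ge C+1$, and let $g\in N$. For $v\in\rho(g)$, the interval $I_{h_n}(g)$ contains $\lambda_n(v)$, which tends to zero. So
$$|h_n\circ g-h_n|\le k\qquad\text{for most }n.\tag{7}$$

Let $u_n=\lambda_n/|\lambda_n|$ and $u=\lim u_n$, so $u$ is a linear form of norm one. The set $E_n=\{h_n\ge0\}$ is closed, connected and unbounded, and $u_n$ attains a minimum on it. After adding an integer to $h_n$, which translates $E_n$ by a lattice vector, we may assume that the minimum is attained in $Q$. Then $u_n\ge-2$ on $E_n$.

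Choose $m_n\in\mathbb Z^2$ with $\lambda_n(m_n)=1$. Then $0<u_n(m_n)\le1$. By (7), for each $g\in N$ and most $n$,
$$gE_n\subset\{h_n\ge-k\}=E_n-km_n\subset\{u_n\ge-k-2\}.\tag{8}$$

The closure of the image of $E_n$ in $\Sigma$ is a continuum. It meets the image of $Q$ and contains one end, which is the same for most $n$ and is fixed by $G_2$. Let $E$ be the Hausdorff limit of these continua, and let $Z$ be the closure of $G_2E$.

Then $Z$ is an invariant continuum with more than one point. By (8) it misses the image of the half-plane $H=\{u<-k-2\}$. Let $U$ be the complementary component of $Z$ containing that image. Each $g\in N$ moves points a bounded distance, so $gH$ meets $H$. Hence $U$ is invariant, and $G_2$ acts on its circle of prime ends.

If this action has infinite image, we are done. Otherwise its kernel has finite index in $G$ and fixes $\partial U$ pointwise. The set $\partial U$ is infinite, so it contains a point that is not an end. The image of this point in $T^2$ has a finite $G$-orbit. ∎

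### 4.4 Lattices

We quote three theorems. Let $\Gamma$ be a lattice in a connected simple linear Lie group of real rank at least two.

- No isometric action of $\Gamma$ on a geodesic Gromov hyperbolic space has a loxodromic element (Haettel [12]).
- If the symmetric space is not Hermitian, then $H^2_b(\Gamma;\mathbb R)=0$ (Burger–Monod [5, 7]).
- Every action of $\Gamma$ on the circle by homeomorphisms has finite image (Deroin–Hurtado [8]).

**Theorem D.** *Let $\Gamma$ be a lattice in a connected simple linear Lie group of real rank at least two whose symmetric space is not Hermitian. Then every action of $\Gamma$ by homeomorphisms on the torus or the Klein bottle has a finite orbit.*

*Proof.* An action on the Klein bottle lifts to an orientation-preserving action on its orientation cover, so it suffices to treat the torus.

The group $\Gamma$ has property (T), so its image in the virtually free group $\mathrm{GL}(2,\mathbb Z)$ is finite. After passing to a finite index subgroup, $\Gamma$ acts by homeomorphisms isotopic to the identity.

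Every finite index subgroup of $\Gamma$ is again a lattice. So it has finite abelianization and vanishing second bounded cohomology. No element is loxodromic on $\mathcal C^\dagger$, so no element is fat. Theorem C applies, and the Deroin–Hurtado theorem excludes its second alternative. ∎

For Hermitian groups the proof stops because $\tau$ may represent a multiple of the bounded Kähler class. A positive answer to the following question would remove this obstacle.

**Question 4.4.1.** Suppose a countable group $G$ acts on $T^2$ with no fat element. Must $\widetilde G$ act on $\mathbb R$ with $\mathbb Z^2$ acting by a non-trivial group of translations?

Theorem A gives a positive answer for minimal actions with bounded deviation in a rational direction. Theorem B gives one whenever every homogeneous quasimorphism on $\widetilde G$ is a homomorphism.

## References

[1] J. Bowden, S. Hensel, R. Webb, *Quasi-morphisms on surface diffeomorphism groups*, J. Amer. Math. Soc. 35 (2022).

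[2] J. Bowden, S. Hensel, K. Mann, E. Militon, R. Webb, *Rotation sets and actions on curves*, Adv. Math. 408 (2022).

[3] E. Breuillard, K. Fujiwara, *On the joint spectral radius for isometries of non-positively curved spaces and uniform growth*, Ann. Inst. Fourier 71 (2021).

[4] A. Brown, D. Fisher, S. Hurtado, *Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)*, Ann. of Math. 196 (2022).

[5] M. Burger, N. Monod, *Bounded cohomology of lattices in higher rank Lie groups*, J. Eur. Math. Soc. 1 (1999).

[6] D. Calegari, *Circular groups, planar groups, and the Euler class*, Geom. Topol. Monogr. 7 (2004), 431–491.

[7] M. Burger, N. Monod, *Continuous bounded cohomology and applications to rigidity theory*, Geom. Funct. Anal. 12 (2002).

[8] B. Deroin, S. Hurtado, *Non left-orderability of lattices in higher rank semi-simple Lie groups*, arXiv:2008.10687.

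[9] B. Deroin, V. Kleptsyn, A. Navas, K. Parwani, *Symmetric random walks on $\mathrm{Homeo}_+(\mathbb R)$*, Ann. Probab. 41 (2013).

[10] É. Ghys, *Actions de réseaux sur le cercle*, Invent. Math. 137 (1999).

[11] P.-A. Guihéneuf, E. Militon, *Parabolic isometries of the fine curve graph of the torus*, arXiv:2302.08184.

[12] T. Haettel, *Hyperbolic rigidity of higher rank lattices*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[13] S. Hensel, F. Le Roux, *Rotation sets and axes in the fine curve graph for torus homeomorphisms*, arXiv:2509.26156.

[14] J. Hyde, *The group of boundary fixing homeomorphisms of the disc is not left-orderable*, Ann. of Math. 190 (2019).

[15] T. Jäger, *Linearization of conservative toral homeomorphisms*, Invent. Math. 176 (2009).

[16] T. Jäger, F. Tal, *Irrational rotation factors for conservative torus homeomorphisms*, Ergodic Theory Dynam. Systems 37 (2017).

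[17] R. J. Koch, *Arcs in partially ordered spaces*, Pacific J. Math. 9 (1959).

[18] R. Lyndon, P. Schupp, *Combinatorial group theory*, Springer, 1977.

[19] M. Misiurewicz, K. Ziemian, *Rotation sets for maps of tori*, J. London Math. Soc. 40 (1989).

[20] R. L. Moore, *Concerning upper semi-continuous collections of continua*, Trans. Amer. Math. Soc. 27 (1925).

[21] Ch. Pommerenke, *Boundary behaviour of conformal maps*, Springer, 1992.
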